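\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\title{The roughening transition of the dimer model\\ in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

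\begin{abstract}
We study dimer covers of $\ZZ^d$, $d\ge3$, with edge weights $\nu^\beta$, where $\nu$ is mirror symmetric and periodic with an arbitrary period.

We prove that for generic $\nu$ the model has a roughening transition at a finite temperature, which its planar counterpart does not. For large $\beta$ the free energy has a facet and monomers are confined. For small $\beta$ the facet is absent and monomers have long-range order.

We also prove that the transition is continuous. Both phases are open in the space of weights, and they are separated by critical weights at which the facet and the order parameter both vanish. The main tool is an infrared bound valid for every period. It comes from the fact that the transfer matrix and its inverse preserve locality.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Preface}
A cold crystal is bounded by flat facets. On heating, a facet shrinks and is expected to disappear at a finite \emph{roughening temperature}. Berggren and Borodin~\cite{BB} set out to find this transition in dimer models. They raised periodic edge weights to a power $\beta$, and used tropical geometry to describe the crystal that the Aztec diamond forms as $\beta\to\infty$. The other half of the picture, a temperature above which the facet is gone, is missing in the plane. By the theory of Kenyon--Okounkov--Sheffield~\cite{KOS}, a planar facet closes only when the spectral curve acquires a node, and it can persist at arbitrarily high temperatures, see Remark~\ref{rem:plane}.

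In dimension $d\ge3$ there is no spectral curve, but the free energy and its facets still make sense. Physicists distinguish a crystalline phase, in which monomers are confined, from a \emph{Coulomb phase}, in which they can be separated at a bounded cost~\cite{HKMS}. Simulations of dimers with plaquette interactions show a transition between the two~\cite{Alet}. It appears to be continuous, and of XY type when a single ground state is favored~\cite{Chen}.

On the rigorous side, Chandgotia--Sheffield--Wolfram~\cite{CSW} established the variational principle for the uniform model on $\ZZ^3$. Taggi~\cite{Tag} proved long-range order of monomers in the uniform model for all $d\ge3$, after earlier results of Salmhofer--Seiler~\cite{SS} in higher dimensions. Quitmann--Taggi~\cite{QT} deduced the existence of macroscopic double-dimer loops, and Klippel--Taggi--Wu~\cite{KTW} treated other translation-invariant weights. To our knowledge, no transition between the two phases has been established for periodically weighted dimer covers of $\ZZ^d$.

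The goal of this paper is to prove that this transition exists and is continuous.

\subsection{The dimer model and its phases}
Fix $d\ge3$ and an integer $p\ge1$. A vertex $v\in\ZZ^d$ is black if the sum of its coordinates is even, and white otherwise. We write $b$ and $w$ for black and white vertices, and set $\eps(b)=1$, $\eps(w)=-1$. The hyperplanes $\{v_i=jp-\frac12\}$, with $1\le i\le d$ and $j\in\ZZ$, are called \emph{mirrors}. Let $\cW$ be the finite-dimensional space of positive edge weights invariant under the reflections in all mirrors. Such weights are periodic under $\LL=2p\ZZ^d$, and we call $\{0,\dots,2p-1\}^d$ the \emph{cell}.

For example, let $p=1$, give weight $a$ to the edges of the cubes $2z+\{0,1\}^d$, $z\in\ZZ^d$, and weight $1$ to all other edges. We call these the \emph{two-periodic weights}. For $d=2$ they are the weights of the two-periodic Aztec diamond~\cite{CJ}.

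For a dimer cover $M$, let $M(b)$ be the partner of $b$. The \emph{free energy} in a magnetic field $B\in\RR^d$ is
\begin{equation}\label{eq:Phi}
\Phi(\nu,B)=\max_\mu\Big\{h(\mu)+(2p)^{-d}\,\EE_\mu\sum_{b\in\text{cell}}\big(\log\nu(bM(b))+B\cdot(M(b)-b)\big)\Big\}.
\end{equation}
Here $\mu$ runs over the $\LL$-invariant probability measures on dimer covers of $\ZZ^d$, and $h$ is the entropy per vertex. The function $\Phi$ is continuous, and it is convex in $B$. It is the Legendre dual of the surface tension, so its graph is the equilibrium crystal. In the plane it is the Ronkin function of~\cite{KOS}, up to normalization.

A reflection exchanges the colors. Hence a reflection in direction $i$ preserves $B_i$ and reverses the other components of $B$. It follows that $\Phi(\nu,te_i)$ is even in $t$, and by convexity
\begin{equation}\label{eq:axis}
\Phi(\nu,B)\ge\Phi(\nu,B_ie_i)\ge\Phi(\nu,0).
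\end{equation}
The \emph{central facet} is the convex set
\[
\cF(\nu)=\{B\in\RR^d:\Phi(\nu,B)=\Phi(\nu,0)\}.
\]

Let $\TT=(\ZZ/2pn\ZZ)^d$ be the torus, with $V=(2pn)^d$ vertices. Let $C_{\nu,n}(b,w)$ be the total weight of the dimer covers of $\TT\setminus\{b,w\}$ divided by that of the dimer covers of $\TT$. The \emph{monomer correlation} $C_\nu$ and the \emph{condensate} $m(\nu)\ge0$ are defined by
\begin{equation}\label{eq:Cm}
C_\nu(b,w)=\lim_{n\to\infty}C_{\nu,n}(b,w),\qquad m(\nu)^2=\lim_{n\to\infty}\frac4{V^2}\sum_{b,w\in\TT}C_{\nu,n}(b,w).
\end{equation}
These limits exist by Theorem~\ref{thm:limits} below. We say that $\nu$ is \emph{smooth} if $\cF(\nu)\ne\{0\}$, \emph{rough} if $m(\nu)>0$, and \emph{critical} if it is neither. As in~\cite{BB}, \emph{generic} means that $\log\nu$ lies outside a finite union of hyperplanes.

\begin{theorem}\label{thm:main}
Let $\nu\in\cW$ be generic, or two-periodic with $a\neq1$. There are $0<\beta_1\le\beta_2<\infty$ such that $\nu^\beta$ is rough for $0\le\beta<\beta_1$, smooth for $\beta>\beta_2$, and critical for $\beta\in\{\beta_1,\beta_2\}$. Moreover,
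\[
\lim_{\beta\to\beta_1}m(\nu^\beta)=0\qquad\text{and}\qquad\lim_{\beta\to\beta_2}\operatorname{diam}\cF(\nu^\beta)=0 .
\]
\end{theorem}

The next theorem describes the three cases for all weights, generic or not. In particular, it shows that they exclude one another. Distances are measured in the supremum norm.

\begin{theorem}\label{thm:phases}
The smooth weights and the rough weights form disjoint open subsets of $\cW$.
\begin{enumerate}
\item If $\nu$ is smooth, then $\cF(\nu)$ contains a neighborhood of $0$, the correlation $C_\nu(b,w)$ decays exponentially in $|b-w|$, and $m(\nu)=0$.
\item If $\nu$ is rough, then $\Phi(\nu,B)-\Phi(\nu,0)\ge c\,m(\nu)^2|B|^2$ for all small $B$. In particular, $\cF(\nu)=\{0\}$.
\item If $\nu$ is critical, then for all $\ell\ge2$,
\[
c\,\ell\le\sum_{b\in\text{\rm cell}}\ \sum_{w:|w-b|\le\ell}C_\nu(b,w)\le K\ell^2 .
\]
\end{enumerate}
The constants $c,K>0$ are locally uniform in $\nu$.
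\end{theorem}

Both theorems rest on the following continuity statement, which also rules out latent heat.

\begin{theorem}\label{thm:limits}
For every $\nu\in\cW$ the limits~\eqref{eq:Cm} exist, and the dimer measures on $\TT$ converge locally to a measure $\mu_\nu$. The quantities $\mu_\nu$, $C_\nu(b,w)$ and $m(\nu)$ depend continuously on $\nu\in\cW$.
\end{theorem}

\begin{remark}\label{rem:plane}
Theorem~\ref{thm:main} fails for $d=2$. By~\cite{KOS}, the central facet of a planar model has non-empty interior unless the spectral curve has a real node over $B=0$. This requires the characteristic polynomial to vanish at one of the points $(\pm1,\pm1)$. Its values at these points are finite exponential sums in $\beta$, and for generic $\nu\in\cW$ each has a unique dominant term. So the facet is present for all but finitely many $\beta$.
\end{remark}

We do not prove that $\beta_1=\beta_2$, since we know of no monotonicity in $\beta$. We also do not treat facets of non-zero slope, or weights without mirror symmetry.

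\subsection{The transfer matrix and the infrared bound}
The usual proof of an infrared bound, by Gaussian domination~\cite{FSS,Tag}, needs a mirror through every edge. For $p>1$ most edges cross no mirror. We use instead that Lieb's transfer matrix~\cite{Lieb} is a product of invertible local factors. A commutator estimate then replaces Gaussian domination, much as in the derivation of infrared bounds from the K\"all\'en--Lehmann representation~\cite{GJ}. A transfer matrix is also used in the corrected version of~\cite{Tag}, to sharpen the bound for the uniform model.

Our constant is not explicit, so the bound does not by itself give long-range order. It gives a rate of clustering that is uniform in the weights. We combine this with the path swapping of~\cite{She,CSW} and with unique factorization of polynomials to show that the infinite-volume limit is unique. Continuity of $m$ follows, as it does for the Ising model in~\cite{ADS}, and long-range order then spreads from the uniform weights to a neighborhood of them. Finally, the same commutator estimate gives a Bogoliubov inequality, in the spirit of~\cite{MW}, which links the condensate to the facet.

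\subsection*{Outline of the paper}
Section~\ref{sec:background} introduces the monomer--dimer model and states the results that we quote. Section~\ref{sec:transfer} contains the transfer matrix estimates. In Section~\ref{sec:limit} we prove Theorem~\ref{thm:limits}, and in Section~\ref{sec:facets} we prove Theorems~\ref{thm:phases} and~\ref{thm:main}.

\section{Background}\label{sec:background}

\subsection{The monomer--dimer model on the torus}
Let $n\ge3$. Besides $\nu$, we use a monomer activity $x\in[0,1]$ and a field $t\in[-1,1]$. The field multiplies the weight of each edge $\{u,u+e_1\}$ with $u_1\in2p\ZZ-1$ by $e^{t\eps(u)}$. The modified weights, still denoted by $\nu$, remain invariant under the mirrors in direction $1$.

The \emph{flux} through a plane $\{v_1=j-\frac12\}$ is the sum of $\eps(u)$ over the dimers $\{u,u+e_1\}$ that cross it. In a dimer cover of $\TT$ it does not depend on $j$. So for $x=0$ the field $t$ is equivalent to the magnetic field $B=te_1/2p$.

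For a set of edges $A$, let $\nu(A)$ be the product of their weights. For $S\subset\TT$, set
\[
Z(S)=\sum_{M\text{ matching of }\TT\setminus S}\nu(M)\,x^{V-|S|-2|M|},\qquad Z=Z(\emptyset),\qquad R_S=\frac{Z(S)}Z .
\]
Under the corresponding probability measure, a matching $A$ with vertex set $S$ is contained in $M$ with probability $\nu(A)R_S$. We put $R_{uu}=0$ and
\[
\chi_{uv}=R_{uv}-R_uR_v,\qquad \varphi_n(x,t)=\frac1V\log Z,\qquad \bar R=\frac1V\sum_vR_v=\partial_x\varphi_n .
\]
Let $\Lambda_\ell=\{-2p\ell,\dots,2p\ell-1\}^d$, which is a union of $(2\ell)^d$ translates of the cell. Unless stated otherwise, constants $K,c>0$ depend only on $d$, $p$ and a compact subset of $\cW$ in which $\nu$ varies. They may change from line to line.

The first identity below is due to Heilmann--Lieb~\cite{HL}.

\begin{lemma}\label{lem:HL}
With $\gamma$ running over the self-avoiding paths from $u$ to $v$,
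\begin{equation}\label{eq:HL}
|\chi_{uv}|=-\eps(u)\eps(v)\chi_{uv}=\sum_\gamma\nu(\gamma)R_\gamma^2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:ward}
x\sum_v|\chi_{uv}|=R_u .
\end{equation}
\end{lemma}
\begin{proof}
For $u=v$, identity~\eqref{eq:HL} is trivial. Otherwise, superimpose the two matchings in a term of $Z(\{u\})Z(\{v\})$ or of $Z\,Z(\{u,v\})$, and follow the alternating path from $u$. If it does not end at $v$, exchange the two matchings along it. This is a weight-preserving bijection between such terms of the two products. The terms in which the path is a given $\gamma$ ending at $v$ have total weight $\nu(\gamma)Z(\gamma)^2$. They occur in the first product if $\gamma$ has even length, and in the second if it has odd length. This proves~\eqref{eq:HL}.

The sum of $\eps(v)$ over the unmatched vertices is $0$ for a matching of $\TT$, and $-\eps(u)$ for a matching of $\TT\setminus\{u\}$. Hence $x\sum_v\eps(v)R_v=0$ and $x\sum_v\eps(v)R_{uv}=-\eps(u)R_u$. This gives~\eqref{eq:ward}.
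\end{proof}

\subsection{Previous results}
We use two results as black boxes. The first is the Lanford--Ruelle theorem~\cite[Theorem 4.2]{Rue}. Consider a subshift of finite type with a local potential, and an invariant measure that maximizes entropy plus mean potential. Such an \emph{equilibrium measure} is a Gibbs measure. That is, given the configuration outside a finite set, the admissible completions have probabilities proportional to their weights. We apply this to pairs of dimer covers, under the action of $\LL$.

The second concerns the uniform weights.

\begin{theorem}[Theorem 2.1 of \cite{Tag}]\label{thm:taggi}
If $d\ge3$ and $\nu\equiv1$, then
\[
\liminf_{n\to\infty}\frac2V\sum_{w\in\TT}C_{\nu,n}(0,w)>0 .
\]
\end{theorem}

We refer to the corrected arXiv version of~\cite{Tag}, which repairs the published proof for $d=3$.

\section{The transfer matrix}\label{sec:transfer}
The aim of this section is to prove an infrared bound and a Bogoliubov inequality on the finite torus, uniformly in $x$, $t$ and $n$.

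\subsection{Construction and a priori bounds}
Write vertices as $(j,y)$ with $y\in\Sigma=(\ZZ/2pn\ZZ)^{d-1}$, and set $N=n^{d-1}$. The dimers between layers $j-1$ and $j$ are described by a subset $\eta\subset\Sigma$. We regard these subsets as an orthonormal basis of $\bigotimes_{y\in\Sigma}\mathbb C^2$, and define three kinds of operators:
\begin{itemize}
\item $c_y$ removes $y$ from $\eta$, and gives $0$ if $y\notin\eta$;
\item $\Pi$ replaces $\eta$ by its complement;
\item $D_j$ multiplies $\eta$ by the square root of the weight of the corresponding dimers between layers $j-1$ and $j$.
\end{itemize}
Set
\[
E_j=\prod_{y\sim y'}\big(1+\nu((j,y)(j,y'))c_yc_{y'}\big)\prod_y(1+xc_y),\qquad L_j=D_{j+1}E_j\Pi D_j .
\]
The $(\eta',\eta)$ entry of $E_j\Pi$ vanishes unless $\eta\cap\eta'=\emptyset$. In that case it is the partition function of layer $j$ with $\eta\cup\eta'$ removed. So $E_j\Pi$ is symmetric, and
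\[
Z=\Tr T^n,\qquad T=L_{2p-1}\cdots L_0 .
\]
Let $\theta$ be the reflection in $\{v_1=p-\frac12\}$. Invariance under $\theta$ gives $L_{2p-1-j}=L_j^{\mathsf T}$. Each $L_j$ is invertible because $c_y^2=0$. Hence $T$ is symmetric and positive definite.

Call an operator \emph{local} if it acts on a set of sites of diameter at most $K$ and has norm at most $K$. Each of $D_j$, $\Pi$, $E_j$ is a product of commuting local operators with local inverses. When a local operator is conjugated by such a product, all factors that do not meet its support cancel. Therefore \emph{conjugation by a bounded number of these matrices, or of their inverses, preserves locality}.

By slab $i$ we mean the layers $2pi,\dots,2pi+2p-1$. For $v=(j,y)$ in slab $0$, define the local operator
\[
a_v=T_v^{-1}c_yT_v,\qquad T_v=E_j\Pi D_jL_{j-1}\cdots L_0 .
\]
Removing $v$ from the graph replaces the corresponding factor $T$ by $Ta_v$. Removing several vertices of the slab replaces it by $T$ times the product of the $a_v$, with later layers on the left. The matrix $c_yE_j\Pi$ is symmetric as well, so
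\begin{equation}\label{eq:transpose}
(Ta_v)^{\mathsf T}=Ta_{\theta v}.
\end{equation}

For a function $g$ of matchings, let $R_{bw}[g]$ be defined as $R_{bw}$, but with the factor $g(M)$ inserted in the sum $Z(\{b,w\})$.

\begin{lemma}\label{lem:apriori}
We have $R_S\le K^{|S|}$ for all $S$. Suppose that a mirror in direction $1$ and its antipodal mirror separate $\{b,w\}$ from the edges on which $g$ depends. Then $|R_{bw}[g]|\le K(\EE g^2)^{1/2}$.
\end{lemma}
\begin{proof}
H\"older's inequality for Schatten norms gives $|\Tr(TX_1\cdots TX_n)|\le\Tr(T^n)\prod_i\|X_i\|$. This proves the first bound.

For the second, fix the dimers that cross the two mirrors, so that the sum factorizes over the two halves of the torus. Apply the Cauchy--Schwarz inequality to the sum over these dimers. If $\vartheta$ denotes the reflection, we obtain $R_{bw}[g]^2\le R_{\{b,w,\vartheta b,\vartheta w\}}\,\EE[g\cdot g\circ\vartheta]\le K\,\EE g^2$.
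\end{proof}

\subsection{The infrared bound}
For $z\in(\ZZ/n\ZZ)^d$ and $k\in\frac{2\pi}n\ZZ^d\cap(-\pi,\pi]^d$, put
\[
W(z)=\sum_{u,v\in\text{cell}}|\chi_{u+2pz,v}|,\qquad \widehat W(k)=\sum_ze^{\mathrm ik\cdot z}W(z).
\]

\begin{proposition}\label{prop:IR}
We have $(1-\cos k_1)|\widehat W(k)|\le K$. If $t=0$, then $|\widehat W(k)|\le K|k|^{-2}$ for $k\ne0$.
\end{proposition}
\begin{proof}
The second claim follows by applying the first in every direction. To prove the first, write $k=(k_1,k')$. For $v$ in the translate of the cell by $2p(z_1,z')$, let $h(v)=e^{-\mathrm ik'\cdot z'}$. Define
\[
s=\sum_{v\in\text{slab }0}\eps(v)h(v)a_v,\qquad \bar s=\sum_{v\in\text{slab }0}\eps(v)\overline{h(v)}a_v,\qquad Y=T^{1/2}sT^{-1/2}.
\]
The reflection $\theta$ preserves $h$ and reverses $\eps$. So~\eqref{eq:transpose} gives $Y^*=-T^{1/2}\bar sT^{-1/2}$. Let $\lambda_\alpha>0$ be the eigenvalues of $T$, and express matrices in a real orthonormal eigenbasis. For all $j\in\ZZ$, set
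\begin{equation}\label{eq:F}
F(j)=-\frac1Z\Tr(T^{n-j}\bar sT^js)=\frac1Z\sum_{\alpha,\alpha'}|Y_{\alpha\alpha'}|^2\lambda_\alpha^j\lambda_{\alpha'}^{n-j}.
\end{equation}
This function is convex. That is, $\Delta F(j)=F(j+1)-2F(j)+F(j-1)\ge0$.

Write $\langle X\rangle=\Tr(T^nX)/Z$. By cyclicity of the trace,
\[
F(0)-F(n)=\langle[s,\bar s]\rangle,\qquad F(-1)-F(n-1)=\langle[s,T\bar sT^{-1}]\rangle .
\]
Each of $s$, $\bar s$ and $T\bar sT^{-1}$ is a sum of local operators, with boundedly many terms near any site. So both commutators have norm at most $KN$. Telescoping,
\begin{equation}\label{eq:fsum}
\sum_{j=0}^{n-1}|\Delta F(j)|=F(n)-F(n-1)-F(0)+F(-1)\le KN .
\end{equation}

Now consider the $n$-periodic function
\[
\widetilde F(j)=-\sum_{u\in\text{slab }j}\ \sum_{v\in\text{slab }0}\eps(u)\eps(v)\overline{h(u)}h(v)R_{uv}.
\]
It equals $F(j)$ for $1\le j\le n-1$. For $j=0$ it differs from $F(0)$ only in the order of the operators $a_u$ and $a_v$, hence by $O(N)$. Therefore $\widetilde F-F=O(N)$ at $j=-1,0,n$, and~\eqref{eq:fsum} holds for $\widetilde F$ with a larger constant.

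Since $R_{\theta v}=R_v$, we have $\sum_{v\in\text{slab }0}\eps(v)h(v)R_v=0$. So $R_{uv}$ may be replaced by $\chi_{uv}$ in $\widetilde F$. By~\eqref{eq:HL},
\[
\sum_{j=0}^{n-1}e^{\mathrm ik_1j}\widetilde F(j)=N\widehat W(k).
\]
Summing by parts twice gives $(2-2\cos k_1)N|\widehat W(k)|\le\sum_{j=0}^{n-1}|\Delta\widetilde F(j)|\le KN$.
\end{proof}

\begin{corollary}\label{cor:cluster}
If $t=0$ and $2\ell\le n$, then
\[
\bigg|\frac1{|\Lambda_\ell|^2}\sum_{u,v\in\Lambda_\ell}|\chi_{uv}|-\frac1{V^2}\sum_{u,v\in\TT}|\chi_{uv}|\bigg|\le K\ell^{2-d}.
\]
If also $x>0$, the second average is at most $K/(xV)$.
\end{corollary}
\begin{proof}
The first average equals $V^{-1}(2p)^{-d}\sum_k|\hat f(k)|^2\widehat W(k)$, where $f$ is the uniform probability distribution on a cube of side $2\ell$. The term $k=0$ is the second average. We have $|\hat f|\le1$ and $n^{-d}\sum_k|\hat f(k)|^2=(2\ell)^{-d}$. By Proposition~\ref{prop:IR}, the remaining terms contribute at most
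\[
Kn^{-d}\sum_{0<|k|\le1/\ell}|k|^{-2}+K\ell^2\ell^{-d}\le K\ell^{2-d},
\]
because $d\ge3$. The last claim follows from~\eqref{eq:ward} and Lemma~\ref{lem:apriori}.
\end{proof}

\subsection{A Bogoliubov inequality}

\begin{proposition}\label{prop:bog}
For all $x\in[0,1]$ and $t\in[-1,1]$,
\[
\partial_t^2\varphi_n\ge c\,(\partial_x\varphi_n-Kx)_+^2 .
\]
\end{proposition}
\begin{proof}
Let $Q$ be the diagonal operator that gives the flux through $\{v_1=-\frac12\}$, minus its mean. Then $\partial_t^2\log Z$ is the variance of the sum of the $n$ translates of this flux. Hence
\[
\frac1n\partial_t^2\log Z=\frac1Z\sum_{j=0}^{n-1}\Tr(T^{n-j}QT^jQ)=\sum_{\alpha,\alpha'}Q_{\alpha\alpha'}^2\,\omega_{\alpha\alpha'},
\]
where
\[
\omega_{\alpha\alpha'}=\frac1{2Z}\sum_{j=0}^{n-1}\big(\lambda_\alpha^j\lambda_{\alpha'}^{n-j}+\lambda_{\alpha'}^j\lambda_\alpha^{n-j}\big)
=\frac{(\lambda_\alpha+\lambda_{\alpha'})(\lambda_\alpha^n-\lambda_{\alpha'}^n)}{2Z(\lambda_\alpha-\lambda_{\alpha'})}.
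\]
The last expression is understood by continuity when $\lambda_\alpha=\lambda_{\alpha'}$.

Take $h\equiv1$ in the previous proof, so that $Y$ is real and antisymmetric. Put
\[
X_{\alpha\alpha'}=Y_{\alpha\alpha'}\frac{\lambda_{\alpha'}-\lambda_\alpha}{\sqrt{\lambda_\alpha\lambda_{\alpha'}}}.
\]
Then~\eqref{eq:F} and~\eqref{eq:fsum} say that $\sum X_{\alpha\alpha'}^2\omega_{\alpha\alpha'}\le KN$. Also, symmetrizing in $\alpha$ and $\alpha'$,
\[
\langle[Q,s]\rangle=\frac1Z\sum Q_{\alpha\alpha'}Y_{\alpha\alpha'}\sqrt{\lambda_{\alpha'}/\lambda_\alpha}\,(\lambda_{\alpha'}^n-\lambda_\alpha^n)=\sum Q_{\alpha\alpha'}X_{\alpha\alpha'}\omega_{\alpha\alpha'} .
\]
The Cauchy--Schwarz inequality now gives $\langle[Q,s]\rangle^2\le KN\,n^{-1}\partial_t^2\log Z$.

It remains to estimate the commutator. For $x=0$ the flux is conserved from layer to layer, and removing $v$ changes it by $-\eps(v)$. Thus $[Q,a_v]=-\eps(v)a_v$ when $x=0$. The operator $a_v$ has bounded support and is Lipschitz in $x$, so in general this identity holds up to an error of norm at most $Kx$. Since $\langle a_v\rangle=R_v$,
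\[
|\langle[Q,s]\rangle|\ge(2p)^dN\bar R-KxN .
\]
As $V=(2p)^dnN$ and $\bar R=\partial_x\varphi_n$, the claim follows.
\end{proof}

\section{The close-packed limit}\label{sec:limit}
Call a sequence of parameters $(\nu_k,x_k,t_k,n_k)$, with $\nu_k\in\cW$, \emph{admissible for $\nu$} if it tends to $(\nu,0,0,\infty)$. Call it a \emph{reference sequence} if in addition $\nu_k=\nu$, $t_k=0$ and $x_kn_k^d\to\infty$. The goal of this section is the following statement, from which Theorem~\ref{thm:limits} will follow.

\begin{proposition}\label{prop:unique}
For each $\nu\in\cW$ there are a measure $\mu_\nu$ and a function $C_\nu$ with the following property. Along every sequence admissible for $\nu$, the measures on the torus converge locally to $\mu_\nu$, and $R_{bw}\to C_\nu(b,w)$ for all $b,w$.
\end{proposition}

\subsection{Limit points}
By Lemma~\ref{lem:apriori}, every admissible sequence has a subsequence along which the measures and all the $R_S$ converge. We call the result a \emph{limit point}. The probability that $v$ is unmatched is $xR_v$, so a limit point is supported on dimer covers.

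\begin{lemma}\label{lem:equilibrium}
We have $\varphi_n(0,t)\to\Phi(\nu,te_1/2p)$ as $n\to\infty$. Every limit point attains the maximum in~\eqref{eq:Phi} for $B=0$.
\end{lemma}
\begin{proof}
Take a maximizer in~\eqref{eq:Phi} with $B=te_1/2p$. Restrict it to a cube of side $2pn$ and delete the dimers that leave the cube. This gives a random matching of $\TT$ with $O(n^{d-1})$ monomers. Its entropy is at least $Vh(\mu)-O(n^{d-1})$. The weights assigned to it by the fields $t$ and $B$ agree up to a factor $e^{O(n^{d-1})}$. The Gibbs variational inequality then gives $\liminf_n\varphi_n(x,t)\ge\Phi(\nu,B)$ for each $x>0$. Since $0\le\partial_x\varphi_n\le K$, the same holds for $x=0$.

Conversely, $\log Z$ is the entropy of the measure on the torus plus its mean log-weight, and the factors $x\le1$ contribute non-positively to the latter. The entropy per vertex is upper semicontinuous under local convergence. This gives $\limsup_n\varphi_n(0,t)\le\Phi(\nu,B)$. It also gives the second claim, because $\varphi_n$ is uniformly Lipschitz in $(\log\nu,x,t)$ and so tends to $\Phi(\nu,0)$ along admissible sequences.
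\end{proof}

Given two matchings $M$ and $M'$, write $u\leftrightarrow v$ if $u$ and $v$ lie on the same component of the symmetric difference $M\triangle M'$. The use of these components to bound correlations goes back to van den Berg~\cite{vdB}.

\begin{lemma}\label{lem:connect}
Let $M$ and $M'$ be independent samples, either from one measure on the torus or from two limit points with the same $\nu$. If $|u-v|\ge5$, then
\[
\PP[u\leftrightarrow v]\le K\sum_{|u'-u|\le1}\ \sum_{|v'-v|\le1}|\chi_{u'v'}|^{1/2},
\]
where $\chi$ is taken in the law of $M$.
\end{lemma}
\begin{proof}
Trim at most one edge from each end of a path joining $u$ to $v$ in $M\triangle M'$. This leaves a path $\gamma$ from some $u'$ to some $v'$ that starts and ends with edges of $M$. Let $\gamma^\circ$ be $\gamma$ without its endpoints. The probability that the edges of a given $\gamma$ lie alternately in $M$ and $M'$ is $\nu(\gamma)R_\gamma R'_{\gamma^\circ}$, where $R'$ refers to $M'$. We have
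\[
\sum_\gamma\nu(\gamma)R_\gamma R'_{\gamma^\circ}\le\Big(\sum_\gamma\nu(\gamma)R_\gamma^2\Big)^{1/2}\Big(\sum_\gamma\nu(\gamma)(R'_{\gamma^\circ})^2\Big)^{1/2}.
\]
By~\eqref{eq:HL}, together with Fatou's lemma in the case of limit points, the first sum on the right is at most $|\chi_{u'v'}|$. In the same way, the second is at most $K$ times a sum of boundedly many values of $|\chi'|$. These are bounded by Lemma~\ref{lem:apriori}.
\end{proof}

Fix a limit point $\mu_1$ of a reference sequence. Let $M$ be distributed according to $\mu_1$, and $M'$ independently according to any limit point. Corollary~\ref{cor:cluster}, Lemma~\ref{lem:connect} and Jensen's inequality give
\begin{equation}\label{eq:thin}
\frac1{|\Lambda_\ell|^2}\sum_{u,v\in\Lambda_\ell}\PP[u\leftrightarrow v]\le K\ell^{1-d/2}.
\end{equation}
The same bound holds, up to $o(1)$, for two independent samples on the torus along the reference sequence.

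\subsection{Balanced matchings}
We next show that a matching with no macroscopic flux contains no frozen edges. The argument is related to the patching theorem of~\cite{CSW}.

An \emph{$r$-block} is a translate of $\Lambda_r$ by a vector in $4pr\ZZ^d$. For an $r$-block $D$, let
\[
J(D)=\frac1{|D|}\sum_{b\in D\text{ matched}}(M(b)-b).
\]
Let $I_\ell=\{-\ell,\dots,\ell\}^d$.

\begin{definition}
A matching of $\ZZ^d$ is \emph{balanced} if it leaves finitely many vertices unmatched and
\[
\liminf_{r\to\infty}\ \liminf_{\ell\to\infty}\ \big(\text{average of $|J(D)|$ over the $r$-blocks $D$ that meet $I_\ell$}\big)=0 .
\]
\end{definition}

Along a reference sequence, the mean of $J(\Lambda_r)$ vanishes by mirror symmetry. Take two independent samples on the torus. Given their superposition, each component of $M\triangle M'$ is distributed between $M$ and $M'$ by an independent fair coin. So the covariance of $M(b)-b$ and $M(b')-b'$ is $O(\PP[b\leftrightarrow b'])$, and~\eqref{eq:thin} yields
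\begin{equation}\label{eq:J}
\EE_{\mu_1}|J(\Lambda_r)|^2\le Kr^{1-d/2}.
\end{equation}
By Fatou's lemma, a sample from $\mu_1$ is almost surely balanced.

\begin{lemma}\label{lem:balanced}
Let $M$ be balanced. If $M$ is a dimer cover, then every edge outside $M$ lies on a finite alternating cycle. If $M$ leaves exactly two vertices $b_0$ and $w_0$ unmatched, then they are joined by a finite alternating path.
\end{lemma}
\begin{proof}
Call a set of vertices $S$ \emph{closed} if it contains all neighbors of its black vertices and the partners of its matched white vertices. An edge of the boundary $\partial S$ then has its white end in $S$ and is not a dimer. The complement of $S$ has the same property with the colors exchanged.

Send the flow $f(bw)=\frac1{2d}-\mathbf 1[bw\in M]$ from $b$ to $w$ along each edge. Its divergence is $\eps(v)$ at an unmatched vertex $v$, and zero elsewhere. For closed $S$ and finitely supported $\psi$, summation by parts gives
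\begin{equation}\label{eq:parts}
\frac1{2d}\sum_{bw\in\partial S}\psi(w)=\sum_{b\in S}\sum_{w\sim b}f(bw)\big(\psi(b)-\psi(w)\big)-\sum_{v\in S\text{ unmatched}}\eps(v)\psi(v).
\end{equation}

We claim that $S$ or its complement is finite. Suppose not. In this paragraph and the next, constants may depend on $M$. Let $\sigma(\ell)=|S\cap I_\ell|$. Taking $\psi=\mathbf 1_{I_\ell}$ shows that at most $K(\sigma(\ell)-\sigma(\ell-1)+1)$ edges of $\partial S$ have their white end in $I_\ell$. In particular, there are $O(\ell^{d-1})$ such edges. The isoperimetric inequality for $S\cap I_\ell$ gives
\[
\sigma(\ell)^{1-1/d}\le K\big(\sigma(\ell)-\sigma(\ell-1)+1\big).
\]
Since $\sigma(\ell)\to\infty$, it follows that $\sigma(\ell)\ge c\ell^d$ for large $\ell$. The same holds for the complement. By the isoperimetric inequality in a cube, $I_\ell$ contains at least $c\ell^{d-1}$ edges of $\partial S$.

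Now take $\psi(v)=\psi_0(v/\ell)$, where $\psi_0\ge0$ is smooth, supported in $[-1,1]^d$, and equal to $1$ on $[-\frac12,\frac12]^d$. The left side of~\eqref{eq:parts} is at least $c\ell^{d-1}$. By Taylor's formula, the right side equals
\[
\sum_{b\in S\text{ matched}}\nabla\psi(b)\cdot(M(b)-b)+O(\ell^{d-2}).
\]
Split this sum into $r$-blocks. The blocks that contain an edge of $\partial S$ contribute $O_r(\ell^{d-2})$ in total. The blocks contained in $S$ contribute at most $O_r(\ell^{d-2})$ plus $K\ell^{d-1}$ times the average of $|J(D)|$. Since $M$ is balanced, suitable choices of $r$ and then $\ell$ give a contradiction. This proves the claim.

If $S$ is finite and non-empty, then~\eqref{eq:parts} with $\psi=1$ near $S$ shows that $S$ contains more unmatched white vertices than unmatched black ones. Likewise, a finite non-empty complement contains more unmatched black vertices than white ones.

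Consider the vertices that can be reached from a given vertex by stepping from black vertices to neighbors and from white vertices to partners. They form a closed set. If $M$ is a dimer cover, this set must be $\ZZ^d$. For $bw\notin M$, a shortest route from $w$ to $b$ then forms an alternating cycle with $bw$. In the second case, no closed set contains $b_0$ but not $w_0$. So there is a route from $b_0$ to $w_0$, and a shortest one is alternating.
\end{proof}

\subsection{Uniqueness of the limiting measure}\label{sec:swap}
Let $\mu_2$ be any limit point for $\nu$. We prove that $\mu_2=\mu_1$.

Sample $(M,M')$ from $\mu_1\times\mu_2$, and let $U=M+M'$ be the superposition, with multiplicities. On each component of $M\triangle M'$, finite or infinite, exchange the two covers with probability $\frac12$, independently. Call the result $(\widetilde M,\widetilde M')$. It has the same superposition $U$, and hence the same mean log-weight.

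In a box $\Lambda$, the entropy of $(\widetilde M,\widetilde M')$ is at least that of $U$ plus $\log2$ times the expected number of cycles of $M\triangle M'$ inside $\Lambda$. The entropy of $(M,M')$ is at most the same quantity plus $O(|\partial\Lambda|)$. By Lemma~\ref{lem:equilibrium} and subadditivity of entropy, $\mu_1\times\mu_2$ is an equilibrium measure for pairs of covers. So the law of $(\widetilde M,\widetilde M')$ is one too, and by the Lanford--Ruelle theorem both are Gibbs measures. In particular, given either pair outside a box, its two members are independent inside the box.

Let $\cT$ and $\widetilde\cT$ be the tail $\sigma$-fields of the two pairs.

\begin{lemma}\label{lem:tails}
If $g$ is a function of $U$ on finitely many edges, then $\EE[g\mid\cT]=\EE[g\mid\widetilde\cT]$ almost surely.
\end{lemma}
\begin{proof}
Assume $|g|\le1$, and denote the two sides by $G$ and $\widetilde G$. Let $G^r$ and $\widetilde G^r$ be the conditional expectations of $g$ given the respective pair on the edges not contained in $\Lambda_r$. Fix $\delta>0$. By martingale convergence, we may choose $r$ so that $g$ depends only on edges in $\Lambda_r$, and so that $\|G^r-G\|_2\le\delta$ and $\|\widetilde G^r-\widetilde G\|_2\le\delta$.

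Let $\Lambda$ be a large cube made of the $r$-blocks $\Lambda_r+z$, $z\in\mathcal I$. Denote translates by a subscript $z$, and put
\[
H_z=\EE[g_z\mid(M,M')\text{ outside }\Lambda]-\EE[g_z\mid(\widetilde M,\widetilde M')\text{ outside }\Lambda].
\]
Conditional expectation is a contraction, so $\|H_z-(G_z-\widetilde G_z)\|_2\le2\delta$. The vector $H=(H_z)$ is determined by the four covers on the edges that leave $\Lambda$. Hence it takes at most $e^{K|\partial\Lambda|}$ values, all in $[-2,2]^{\mathcal I}$.

Given $(M,M')$ on the edges not contained in any of these blocks, the $g_z$ are independent with means $G^r_z$. For each fixed vector $H\in[-2,2]^{\mathcal I}$, Hoeffding's inequality therefore gives
\[
\Big|\sum_zH_z(g_z-G_z^r)\Big|\le\delta|\mathcal I|
\]
outside an event of probability $2e^{-c\delta^2|\mathcal I|}$. By a union bound, this inequality holds for the random vector $H$ with probability tending to $1$ as $\Lambda$ grows. The same is true with $\widetilde G^r_z$ in place of $G_z^r$. Subtracting the two and taking expectations,
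\[
\frac1{|\mathcal I|}\sum_z\EE\big[H_z(G_z^r-\widetilde G_z^r)\big]\le2\delta+o(1).
\]
The left side equals $\EE(G-\widetilde G)^2+O(\delta)$, and $\delta$ was arbitrary.
\end{proof}

Fix $\ell$, and assign a variable $\zeta_e$ to each edge $e$ of $\Lambda_\ell$. Consider the random polynomial
\[
P(\zeta)=\EE\Big[\prod_{e\in M,\ e\subset\Lambda_\ell}\zeta_e\ \Big|\ \cT\Big].
\]
Define $P'$ from $M'$ in the same way, and define $\widetilde P,\widetilde P'$ from $\widetilde M,\widetilde M'$ and $\widetilde\cT$. All four have degree at most one in each variable and take the value $1$ at $\zeta\equiv1$. By the conditional independence noted above and martingale convergence, $PP'$ is the generating function of $U$ given $\cT$. Similarly, $\widetilde P\widetilde P'$ is the generating function of $U$ given $\widetilde\cT$. Lemma~\ref{lem:tails} thus says that, almost surely,
\begin{equation}\label{eq:factor}
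PP'=\widetilde P\widetilde P' .
\end{equation}

Every variable occurs in $P$. Indeed, by Lemma~\ref{lem:balanced} and the Gibbs property, almost surely the probability of $\{e\in M\}$ given the pair outside $\Lambda_r$ is positive for some $r$. On the tail event $\{\PP[e\in M\mid\cT]=0\}$, all these conditional probabilities vanish almost surely. So that event is null.

Furthermore, $P$ is irreducible. In a non-trivial factorization $P=P_1P_2$, each variable occurs in exactly one factor. Since $\Lambda_\ell$ is connected, there are then edges $e,e'$ with a common vertex such that $\zeta_e$ occurs in $P_1$ and $\zeta_{e'}$ in $P_2$. This gives $\partial_{\zeta_e}\partial_{\zeta_{e'}}P\ne0$, although $e$ and $e'$ cannot both be dimers.

By~\eqref{eq:factor}, $P$ divides $\widetilde P$ or $\widetilde P'$. Comparing degrees, the quotient is a constant, which must be $1$. So $(\widetilde P,\widetilde P')$ equals $(P,P')$ or $(P',P)$. One of these alternatives holds for infinitely many $\ell$, and hence for all $\ell$.

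Now let $g$ be a local function of one cover. Let $A_\ell$ be the average of $g_z(M)-g_z(M')$ over $z\in\LL\cap\Lambda_\ell$, and define $\widetilde A_\ell$ likewise. We have shown that $\EE[\widetilde A_\ell\mid\widetilde\cT]=\pm\EE[A_\ell\mid\cT]$. Therefore
\[
|\EE_{\mu_1}g-\EE_{\mu_2}g|\le\EE\big|\EE[A_\ell\mid\cT]\big|=\EE\big|\EE[\widetilde A_\ell\mid\widetilde\cT]\big|\le\|\widetilde A_\ell\|_2 .
\]
Given $U$, each term of $\widetilde A_\ell$ has mean zero. Two terms are conditionally independent unless some component of $M\triangle M'$ meets both of their supports. So $\|\widetilde A_\ell\|_2\to0$ by~\eqref{eq:thin}. This proves that $\mu_2=\mu_1$. We denote the common limit by $\mu_\nu$.

\subsection{Monomer correlations and the condensate}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
It remains to identify the limit of $R_{bw}$. Along a subsequence, the functionals $R_{bw}[\,\cdot\,]$ converge locally to a finite measure $\rho$ on matchings of $\ZZ^d\setminus\{b,w\}$. These matchings cover every other vertex $v$, because $xR_{bwv}\to0$.

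Let $D$ be an $r$-block outside a fixed slab around $b$ and $w$. Lemma~\ref{lem:apriori} and~\eqref{eq:J} give $\int|J(D)|\,d\rho\le Kr^{(2-d)/4}$. The other blocks form a vanishing fraction of those that meet $I_\ell$. So $\rho$-almost every matching is balanced. By Lemma~\ref{lem:balanced}, it has a finite alternating path from $b$ to $w$.

For a box $\Lambda$ containing $b$ and $w$, let $\xi$ be the set of dimers that leave $\Lambda$. Let $Z_\Lambda(\xi)$ and $Z_\Lambda(\xi;b,w)$ be the total weights of the completions of $\xi$ to a cover of $\Lambda$ and of $\Lambda\setminus\{b,w\}$. If $Z_\Lambda(\xi)>0$, then passing to the limit in the corresponding identity on the torus gives
\[
\rho(\xi)=\mu_\nu(\xi)\,\frac{Z_\Lambda(\xi;b,w)}{Z_\Lambda(\xi)}.
\]
If an alternating path from $b$ to $w$ lies in $\Lambda$, then flipping it shows that $Z_\Lambda(\xi)>0$. Hence $\rho[Z_\Lambda(\xi)=0]\to0$ as $\Lambda\uparrow\ZZ^d$. The total mass of $\rho$ is therefore
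\[
C_\nu(b,w):=\lim_{\Lambda\uparrow\ZZ^d}\EE_{\mu_\nu}\frac{Z_\Lambda(\xi;b,w)}{Z_\Lambda(\xi)},
\]
which depends only on $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}]
Proposition~\ref{prop:unique} with $x_k=t_k=0$ gives the convergence to $\mu_\nu$ and $C_\nu$. It allows the weights to vary along the sequence, so a diagonal argument gives continuity in $\nu$.

Let $m_\ell(\nu)^2$ be the average of $C_\nu(b,w)$ over $b,w\in\Lambda_\ell$. For $x=0$ we have $|\chi_{bw}|=R_{bw}$, and $\chi$ vanishes on pairs of the same color. Let $n\to\infty$ and then $\ell\to\infty$ in Corollary~\ref{cor:cluster}. We find that the second limit in~\eqref{eq:Cm} exists, and that
\begin{equation}\label{eq:ml}
|m_\ell(\nu)^2-m(\nu)^2|\le K\ell^{2-d}.
\end{equation}
So $m^2$ is a locally uniform limit of continuous functions.
\end{proof}

We will also need the following description of the condensate.

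\begin{corollary}\label{cor:R}
Along every reference sequence, $\bar R\to m(\nu)$.
\end{corollary}
\begin{proof}
By mirror symmetry, the averages of $R_v$ over the black and over the white vertices of $\Lambda_\ell$ both equal $\bar R$. Average $R_{bw}=R_bR_w+\chi_{bw}$ over $b,w\in\Lambda_\ell$. Corollary~\ref{cor:cluster} gives $\bar R^2=m_\ell(\nu)^2+O(\ell^{2-d})+o(1)$. Now use~\eqref{eq:ml}.
\end{proof}

\section{Facets and the roughening transition}\label{sec:facets}
In this section we relate the facet to the monomer correlations, and then prove Theorems~\ref{thm:phases} and~\ref{thm:main}. Statements made for direction $1$ hold in every direction, since $\cW$ is preserved by permutations of the coordinates.

\subsection{The facet and the condensate}
Put
\[
\delta(t)=\Phi(\nu,te_1/2p)-\Phi(\nu,0),\qquad \Gamma(x)=\limsup_{n\to\infty}\big(\varphi_n(x,0)-\varphi_n(0,0)\big).
\]
These measure the responses of the free energy to a field and to monomers. The first controls the second.

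\begin{proposition}\label{prop:key}
For $0<x\le1$ and $0<t\le1$,
\[
\Gamma(x/2)\le2\delta(t)+Kx^2/t^2 .
\]
\end{proposition}
\begin{proof}
Let $u(y,\tau)=\varphi_n(y,\tau)-\varphi_n(0,0)$ and $\delta_n=\max\{u(0,t),u(0,-t)\}$. By convexity, $u(0,\tau)\le\delta_n$ for $|\tau|\le t$. By Lemma~\ref{lem:equilibrium}, $\delta_n\to\delta(t)$. Set
\[
\bar u(\tau)=\frac1x\int_0^xu(y,\tau)\,dy .
\]
Since $u$ is increasing in $y$, we have $\bar u(\tau)\le u(x,\tau)$. Proposition~\ref{prop:bog} and Jensen's inequality give, for $|\tau|\le t$,
\[
\bar u''(\tau)\ge c\Big(\frac{u(x,\tau)-u(0,\tau)}x-Kx\Big)_+^2\ge\frac c{x^2}\big(\bar u(\tau)-\delta_n-Kx^2\big)_+^2 .
\]
So $q=\bar u-\delta_n-Kx^2$ satisfies $q''\ge cx^{-2}q_+^2$ on $[-t,t]$. The function
\[
q_0(\tau)=\frac{24}c\,\frac{x^2t^2}{(t^2-\tau^2)^2}
\]
satisfies $q_0''\le cx^{-2}q_0^2$ and blows up at $\pm t$. At a positive maximum of $q-q_0$ we would have $(q-q_0)''>0$, which is impossible. Thus $q(0)\le24x^2/(ct^2)$. Finally, $u(x/2,0)\le2\bar u(0)$, because $u(\,\cdot\,,0)$ is non-negative and increasing.
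\end{proof}

\begin{corollary}\label{cor:facet}
If $m(\nu)>0$, then $\delta(t)\ge c\,m(\nu)^2t^2$ for all small $t$. If $\delta(t)=0$ for some $t\in(0,1]$, then $\sum_wC_\nu(b,w)\le K/t^2$ for all $b$.
\end{corollary}
\begin{proof}
Let $m=m(\nu)>0$. By Corollary~\ref{cor:R}, there are $x_0,A>0$ such that, at zero field, $\bar R\ge m/2$ whenever $A/V\le x\le x_0$. Integrating gives $\Gamma(x)\ge mx/2$ for $x\le x_0$. Proposition~\ref{prop:key} with $x=mt^2/(8K)$ then proves the first claim.

Now let $\delta(t)=0$, so that $\Gamma(x)\le Kx^2/t^2$ for small $x$. The function $\varphi_n$ is convex in $\log x$. Hence, at zero field,
\[
x\bar R\log2\le\varphi_n(2x,0)-\varphi_n(x,0)\le\varphi_n(2x,0)-\varphi_n(0,0).
\]
We can therefore choose an admissible sequence with $x_k>0$ along which $\bar R\le Kx_k/t^2$. Along it, $R_v\to0$ for all $v$, so $\chi_{bw}\to C_\nu(b,w)$. By~\eqref{eq:ward}, $\sum_w|\chi_{bw}|\le K/t^2$. Fatou's lemma completes the proof.
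\end{proof}

\subsection{A finite-size criterion}
For $\ell\ge1$, define
\[
\kappa_\ell(\nu)=\max_b\sum_{w':\ \ell\le|w'-b|\le\ell+1}C_\nu(b,w')\sum_{b'\sim w'}\nu(b'w').
\]
The next proof uses a dimer version of Simon's inequality~\cite{Sim}.

\begin{proposition}\label{prop:simon}
Suppose that $\kappa_\ell(\nu)<1$ for some $\ell$. Then for all $\nu'\in\cW$ close to $\nu$, the correlation $C_{\nu'}$ decays exponentially and $\cF(\nu')$ contains a neighborhood of $0$.
\end{proposition}
\begin{proof}
We work on the torus with weights $\nu'$, with $x=0$, and with field $t$. Define $\kappa$ as $\kappa_\ell$, using these weights and $R_{bw'}$ in place of $C_\nu(b,w')$. By Proposition~\ref{prop:unique}, there are $\kappa_0<1$ and $t_0>0$ such that $\kappa\le\kappa_0$ for all $\nu'$ close to $\nu$, all $|t|\le t_0$ and all large $n$.

Let $|w-b|>\ell+1$. Take a cover $M$ of $\TT\setminus\{b,w\}$ and a cover $M'$ of $\TT$. Their superposition contains a path from $b$ to $w$. Let $b'$ be the first black vertex on it with $|b'-b|>\ell$, and let $w'$ be the preceding vertex. Then $w'b'\in M$ and $\ell\le|w'-b|\le\ell+1$.

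Delete the dimer $w'b'$, and exchange $M$ and $M'$ along the path between $b$ and $w'$. The result is a cover of $\TT\setminus\{b',w\}$ together with a cover of $\TT\setminus\{b,w'\}$. For a given edge $w'b'$ this operation is injective, and it divides the weight by that of the edge. Hence
\[
R_{bw}\le\kappa_0\max_{|b'-b|\le\ell+2}R_{b'w}.
\]
By iteration and Lemma~\ref{lem:apriori}, $R_{bw}$ decays exponentially in $|b-w|$, uniformly in $n$ and $|t|\le t_0$. Taking $t=0$ proves the first claim.

Two covers of $\TT$ have different fluxes in direction $1$ only if their symmetric difference has a cycle winding in that direction. Such a cycle contains two vertices at distance $pn$. By Lemma~\ref{lem:connect}, for independent covers this event has probability exponentially small in $n$. So the variance of the flux is exponentially small, and $\partial_t^2\varphi_n(0,t)\to0$ uniformly for $|t|\le t_0$. The limit $\Phi(\nu',te_1/2p)$ is then affine on this interval. It is also even, so it is constant. The same holds along each axis, and $\cF(\nu')$ is convex.
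\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phases}]
Let $\nu$ be smooth. By~\eqref{eq:axis} and convexity, $\cF(\nu)$ contains a segment of some coordinate axis. Corollary~\ref{cor:facet} shows that $C_\nu$ is summable, so $\kappa_\ell(\nu)\to0$. Proposition~\ref{prop:simon} and~\eqref{eq:ml} now give part~1, and they show that all nearby weights are smooth.

Part~2 follows from Corollary~\ref{cor:facet} and~\eqref{eq:axis}. The rough weights form an open set because $m$ is continuous. They are not smooth, by part~1.

Let $\nu$ be critical. By Proposition~\ref{prop:simon}, $\kappa_j(\nu)\ge1$ for every $j$. Summing over $j<\ell$ gives the lower bound in part~3. The upper bound is~\eqref{eq:ml} with $m(\nu)=0$.
\end{proof}

\subsection{Low temperatures}
The graph $G_*$ in the next definition plays the role of the graph of maximizers in~\cite{BB}.

\begin{definition}
We say that $\nu\in\cW$ has a \emph{local ground state} if there is an $\LL$-periodic function $f$ on the vertices with the following two properties. The weights $\hat\nu(uv)=\nu(uv)e^{-f(u)-f(v)}$ are at most $1$. Every component of the spanning subgraph $G_*$ formed by the edges with $\hat\nu=1$ is finite and has a dimer cover.
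\end{definition}

\begin{lemma}\label{lem:generic}
Generic weights in $\cW$, and two-periodic weights with $a\ne1$, have a local ground state.
\end{lemma}
\begin{proof}
For two-periodic weights take $f$ constant. Then $G_*$ is a disjoint union of unit cubes.

In general, the values of $\log\nu$ on the edges inside the cube $\{0,\dots,p-1\}^d$ and on the edges leaving it are coordinates on $\cW$. Consider non-negative numbers $q(e)$ on these edges that sum to $1$ at each vertex of the cube. Maximize
\[
\sum_{e\text{ inside}}q(e)\log\nu(e)+\frac12\sum_{e\text{ leaving}}q(e)\log\nu(e).
\]
The constraint matrix is the incidence matrix of a bipartite graph with unit columns appended, so it is totally unimodular~\cite{Sch}. Outside finitely many hyperplanes the maximizer $q$ is therefore unique and takes values in $\{0,1\}$.

Strict complementary slackness~\cite{Sch} provides a function $f$ on the cube such that $f(u)+f(v)\ge\log\nu(uv)$ for edges inside, and $2f(u)\ge\log\nu(uv)$ for edges leaving from $u$. Equality holds exactly when $q(uv)=1$. Extend $f$ to $\ZZ^d$ by reflections. Then $G_*$ is a single dimer cover.
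\end{proof}

\begin{lemma}\label{lem:low}
If $\nu$ has a local ground state, then $\nu^\beta$ is smooth for all large $\beta$.
\end{lemma}
\begin{proof}
Replacing $\nu$ by $\hat\nu$ changes the monomer correlations by bounded factors, so we work with $\hat\nu^\beta$ on a large torus. The components of $G_*$ have bounded size, and each has equally many black and white vertices. There is $\lambda>0$ such that $\hat\nu\le e^{-\lambda}$ outside $G_*$.

Given a cover $M$ of $\TT\setminus\{b,w\}$, link two components of $G_*$ whenever a dimer joins them. Consider the cluster of linked components that contains $b$, and suppose that it has $j$ components. By counting colors, it contains $w$. It also contains at least $j-1$ dimers outside $G_*$.

Replace $M$ on this cluster by fixed dimer covers of its components. This produces a cover of $\TT$ whose weight is larger by a factor of at least $e^{\beta\lambda(j-1)}$. Given $b$ and the new cover, there are at most $A^j$ possibilities for $(w,M)$, where $A$ does not depend on $\beta$ or $n$. Thus
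\[
\sum_wC_{\hat\nu^\beta,n}(b,w)\le\sum_{j\ge1}A^je^{-\beta\lambda(j-1)},
\]
which is finite for large $\beta$. Then $\kappa_\ell(\nu^\beta)\to0$ as $\ell\to\infty$, and Proposition~\ref{prop:simon} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:taggi}, $\nu^\beta$ is rough at $\beta=0$. By Lemmas~\ref{lem:generic} and~\ref{lem:low}, it is smooth for large $\beta$. Set
\[
\beta_1=\inf\{\beta\ge0:\nu^\beta\text{ is not rough}\},\qquad\beta_2=\sup\{\beta\ge0:\nu^\beta\text{ is not smooth}\}.
\]
The two phases are open and disjoint by Theorem~\ref{thm:phases}. Hence $0<\beta_1\le\beta_2<\infty$, and neither phase contains $\nu^{\beta_1}$ or $\nu^{\beta_2}$. Continuity of $m$ gives $m(\nu^\beta)\to m(\nu^{\beta_1})=0$ as $\beta\to\beta_1$.

Finally, fix $r>0$. Since $\cF(\nu^{\beta_2})=\{0\}$, the minimum of $\Phi(\nu^\beta,B)-\Phi(\nu^\beta,0)$ over $|B|=r$ is positive at $\beta=\beta_2$. By continuity, it is positive for all $\beta$ near $\beta_2$. For such $\beta$, the convex set $\cF(\nu^\beta)$ lies in $\{|B|<r\}$.
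\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ADS} M. Aizenman, H. Duminil-Copin and V. Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334 (2015).
\bibitem{Alet} F. Alet, G. Misguich, V. Pasquier, R. Moessner and J. L. Jacobsen. Unconventional continuous phase transition in a three-dimensional dimer model. \emph{Phys. Rev. Lett.} 97 (2006).
\bibitem{vdB} J. van den Berg. On the absence of phase transition in the monomer-dimer model. In \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999.
\bibitem{BB} T. Berggren and A. Borodin. Crystallization of the Aztec diamond. arXiv:2410.04187.
\bibitem{CSW} N. Chandgotia, S. Sheffield and C. Wolfram. Large deviations for the 3D dimer model. arXiv:2304.08468.
\bibitem{Chen} G. Chen, J. Gukelberger, S. Trebst, F. Alet and L. Balents. Coulomb gas transitions in three-dimensional classical dimer models. \emph{Phys. Rev. B} 80 (2009).
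\bibitem{CJ} S. Chhita and K. Johansson. Domino statistics of the two-periodic Aztec diamond. \emph{Adv. Math.} 294 (2016).
\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976).
\bibitem{GJ} J. Glimm and A. Jaffe. \emph{Quantum Physics: A Functional Integral Point of View}. Second edition, Springer, 1987.
\bibitem{HL} O. J. Heilmann and E. H. Lieb. Theory of monomer-dimer systems. \emph{Comm. Math. Phys.} 25 (1972).
\bibitem{HKMS} D. A. Huse, W. Krauth, R. Moessner and S. L. Sondhi. Coulomb and liquid dimer models in three dimensions. \emph{Phys. Rev. Lett.} 91 (2003).
\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield. Dimers and amoebae. \emph{Ann. of Math.} 163 (2006).
\bibitem{KTW} A. Klippel, L. Taggi and W. Wu. Dimer model and random lattice permutations with general weights. arXiv:2609.29671.
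\bibitem{Lieb} E. H. Lieb. Solution of the dimer problem by the transfer matrix method. \emph{J. Math. Phys.} 8 (1967).
\bibitem{MW} N. D. Mermin and H. Wagner. Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models. \emph{Phys. Rev. Lett.} 17 (1966).
\bibitem{QT} A. Quitmann and L. Taggi. Macroscopic loops in the 3d double-dimer model. \emph{Electron. Commun. Probab.} 28 (2023).
\bibitem{Rue} D. Ruelle. \emph{Thermodynamic Formalism}. Second edition, Cambridge University Press, 2004.
\bibitem{SS} M. Salmhofer and E. Seiler. Proof of chiral symmetry breaking in strongly coupled lattice gauge theory. \emph{Comm. Math. Phys.} 139 (1991).
\bibitem{Sch} A. Schrijver. \emph{Theory of Linear and Integer Programming}. Wiley, 1986.
\bibitem{She} S. Sheffield. Random surfaces. \emph{Ast\'erisque} 304 (2005).
\bibitem{Sim} B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77 (1980).
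\bibitem{Tag} L. Taggi. Uniformly positive correlations in the dimer model and macroscopic interacting self-avoiding walk in $\ZZ^d$, $d\ge3$. \emph{Comm. Pure Appl. Math.} 75 (2022). Corrected version: arXiv:1909.06558.
\end{thebibliography}

\end{document}
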